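\documentclass[12pt]{amsart}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\title[Almost Linearly Bounding Prime Torsion]{Almost Linearly Bounding Prime Torsion on Elliptic Curves Over Radical Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
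The torsion of an elliptic curve over a number field of degree $d$ is expected to have size at most $d^{1+o(1)}$. We prove this, unconditionally, for points of prime order over every field obtained from a fixed real number field by repeatedly taking real roots of odd order. The bound is $O(d\log^{20}2d)$, and it depends neither on the curve nor on the radicands. Over an arbitrary number field, we show that a larger torsion prime forces primes of residue degree one to be scarce. Both results come from a height bound: a non-CM point of degree $d\leq p/\log^{20}p$ on $Y_1(p)$ has $h(j)=O(pd\log^2p)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Bounds on torsion subgroups}
Let $E_{/F}$ be an elliptic curve over a number field of degree $d$. After the work of Mazur \cite{Maz77} and Kamienny \cite{Kam92}, Merel \cite{Mer96} proved that $\#E(F)[\tors]$ is bounded in terms of $d$. Write $T(d)$ for the best bound. The explicit estimates that come from this method are at least exponential. For points of prime order one has the following.

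\begin{theorem*}[Oesterl\'e, see \cite{DKSS23}]
If $E(F)$ has a point of prime order $p$, then $p\leq(1+3^{d/2})^2$.
\end{theorem*}

The truth should be close to linear. This is known when $E$ has no places of potentially multiplicative reduction.

\begin{theorem*}[\cite{HS99}]
If $j(E)$ is an algebraic integer, then $\#E(F)[\tors]\ll d\log 2d$.
\end{theorem*}

Hindry and Silverman ask whether $T(d)\ll d\log\log d$ for large $d$. This is the upper order for CM curves, by Clark and Pollack \cite{CP17}. CM curves also give points of prime order $p\asymp d$. Other results restrict the field of moduli. For instance, Genao \cite{Gen} shows that among curves with $j$-invariant in a fixed number field, torsion is bounded once a set of degrees of arbitrarily small upper density is removed.

For unrestricted curves, Derickx and Stoll \cite{DS} obtain a linear bound on torsion primes from conjectures on the scarcity of newforms of unexpectedly large analytic rank. A recent announcement of Alp\"oge, reported in \cite[\S1.4]{Tur} and made without proofs, would give $p\ll d^4$.

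\subsection{Almost linear bounds for all curves over certain fields}
We prove an almost linear bound with no condition on the curve and no unproved hypothesis. The condition is placed on the field.

Let $F_0\subset\R$ be a number field. Call $F$ an \textit{odd radical extension} of $F_0$ if there is a chain
\[
F_0\subseteq F_1\subseteq\cdots\subseteq F_s=F\subset\R,\qquad F_{i}=F_{i-1}\bigl(a_i^{1/n_i}\bigr),\quad a_i\in F_{i-1},\quad n_i\textrm{ odd}.
\]
The length of the chain, the $n_i$ and the $a_i$ are all arbitrary. The pure fields $\Q(a^{1/d})$ with $d$ odd are the simplest examples.

\begin{theorem}\label{mainThm}
For every number field $F_0\subset\R$ there is a constant $c(F_0)$ with the following property. If $F$ is an odd radical extension of $F_0$ with $[F:\Q]=d$, and an elliptic curve $E_{/F}$ has an $F$-rational point of prime order $p$, then
\[
p\leq c(F_0)\,d\log^{20}2d.
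\]
\end{theorem}

Theorem \ref{mainThm} is a case of a statement about all number fields. Let $\pi_F(Z)$ be the number of rational primes $\ell\leq Z$ that lie under a prime of $F$ with residue field $\F_\ell$.

\begin{theorem}\label{primesThm}
Let $F$ be a number field of degree $d$, and let $p$ be a prime with $d\leq p/\log^{20}p$. If $p$ exceeds an absolute constant and some elliptic curve over $F$ has an $F$-rational point of order $p$, then for all $Z\geq p$
\[
\pi_F(Z)\ll d^2\log^2p+\frac{Z^{3/2}}{p}.
\]
\end{theorem}

Take $Z=p^2/\log^6p$. Then the theorem says that a torsion prime beyond the almost linear range can occur over $F$ only if all but a proportion $O(\log^{-2}p)$ of the primes up to $Z$ lack a factor of degree one in $F$.

These results fall short of the question of Hindry and Silverman. They concern points of prime order only. They also give nothing for fields, such as Galois extensions of large degree, in which few primes have a factor of degree one.

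\subsection{Strategy of the proof}
By Hasse's bound, a point of order $p$ forces $j(E)$ to have a pole of order at least $p$ at most primes of degree one with norm somewhat below $p^2$. If there are many such primes, then $j(E)$ has height about $p^3/d$. So we need an upper bound for the height which is smaller than this as soon as $d$ is a little smaller than $p$.

Let $D$ be the set of conjugates of a point on $X=X_1(p)$. By Kato's theorem, a truncation of $\sum T_n/n$ almost kills the class of $D$ in the Jacobian. Pair this relation with $D$ under the N\'eron--Tate height. The self-intersections of the points of $D$ give a large term, which must be cancelled. Hence the points of $D\times D$ are unusually close, adelically, to the Hecke curves $T_n\subset X\times X$ with $n\leq p\log p$.

We rule this out with an interpolation determinant, built from sections on $X\times X$ that vanish to high order along those Hecke curves. Two things make the estimate sharp enough. The first is a bound for the intersection of $\sum T_n/n$ with an arbitrary curve on $X\times X$, which loses only logarithms (Proposition \ref{nef}). The second is the diamond operators, which multiply the number of unusually close points by a factor of order up to $p$.

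\subsection{An additional result}
The height bound holds over every number field.

\begin{theorem}\label{heightThm}
Let $p$ be a prime exceeding an absolute constant. If $x\in Y_1(p)(\overline\Q)$ is a non-CM point of degree $d\leq p/\log^{20}p$, then
\[
h(j(x))\ll pd\log^2p .
\]
\end{theorem}

The closest earlier result is due to Parent \cite{Par18}. He combines winding quotients with Arakelov theory and shows, under Brumer's conjecture, that quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\Q)$ have height $O(p^5\log p)$.

\subsection{Acknowledgments}
The use of quotients of rank zero goes back to Mazur, Kamienny and Merel. Auxiliary sections on the square of a curve come from Vojta \cite{Voj91}. The use of automorphisms in Diophantine approximation is Bombieri's \cite{Bom93}, and our determinant is an instance of Bost's slope method \cite{Bos01}. Lemma \ref{modular} adapts Edixhoven's idea \cite{Edi98} of recognizing modular curves by their behavior under Hecke correspondences. Bakker and Tsimerman \cite{BT16} bound intersections with Hecke curves on products of modular curves by hyperbolic geometry.

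\subsection{Definitions and notation}
Throughout, $p$ is a sufficiently large prime. Implied constants are absolute except in \S\ref{radical}. We write $a\leq O(b)$ for an upper bound on a quantity $a$ that may be negative.

Let $X:=X_1(p)$ be the model over $\Q$ whose open part $Y$ classifies pairs $(E,P)$ with $P$ of order $p$. Its genus is $g\leq p^2/24$, and $N:=(p^2-1)/2$ is the degree of $j$. There are $p-1$ cusps $c$, of widths $w_c\in\{1,p\}$. The group $G:=\F_p^\times/\{\pm1\}$ acts by $b(E,P)=(E,bP)$. This action is defined over $\Q$ and is free on non-CM points. We put $h(x):=h(j(x))$, the absolute logarithmic Weil height.

A sum $\sum_v$ runs over the places of a number field $L$ over which the data are defined, with weights $[L_v:\Q_v]/[L:\Q]$. We put $\varepsilon_v:=1$ if $v$ is archimedean or $v\mid p$, and $\varepsilon_v:=0$ otherwise. Finally $B:=p\log p$.

\section{Heights on the Modular Curve}\label{heights}
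\subsection{Local estimates}
At each place $v$, pull back by $j$ the Haar measure on the unit circle (for $v$ archimedean) or the unit mass at the Gauss point (for $v$ finite). Divide by $N$ to get a probability measure $\mu_v$. Let $\gr_v(x,y)$ be the symmetric Green function of $\mu_v$, which tends to $+\infty$ on the diagonal and has mean zero against $\mu_v$ in each variable. See \cite{Zha93} for finite $v$. It is invariant under the diagonal action of $G$.

We compare $\gr_v$ with the Green function of a disc. For $x\in Y(\overline\Q)$ define an open disc $U_{v,x}\ni x$ as follows.
\begin{itemize}
\item If $v\nmid p$ is finite, it is the residue class of $x$ in the smooth model.
\item If $v\mid p$, it is the component containing $x$ of the complement of the skeleton of the semistable model recalled below.
\item If $v$ is archimedean, let $\mathrm{ht}(x)$ be the imaginary part of the reduced period of $x$. If $\mathrm{ht}(x)\geq3$, take the component of $\{\mathrm{ht}>2\}$ containing $x$, together with its cusp. Otherwise take the hyperbolic disc about $x$ of a small absolute radius $r_0$. It is embedded because $\Gamma_1(p)$ is torsion free.
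\end{itemize}
Choose an isomorphism $z_{v,x}$ of $U_{v,x}$ with the open unit disc, sending $x$ to $0$. Put $\iota_v(x,y):=-\log|z_{v,x}(y)|_v$ for $y\in U_{v,x}$, and $\iota_v(x,y):=0$ elsewhere.

Give $M:=j^*\mathcal O(1)$ the metrics that define the Weil height. On $U_{v,x}$ it has an analytic frame of norm $1$ if $v$ is finite, and of norm $e^{O(1)}$ if $v$ is archimedean. Let $\eta:=\Delta(q)(dq/q)^6$, a rational $6$-differential with no zero or pole on $Y$.

\begin{lemma}\label{local}
For $x\in Y(\overline\Q)$ and $y\in X(\overline\Q)$ with $y\neq x$ one has
\begin{align}
\gr_v(x,y)&=\iota_v(x,y)+O(\varepsilon_v\log p),\label{greenDisc}\\
-\log\bigl|\eta/(dz_{v,x})^6\bigr|_v(x)&=\log^+|j(x)|_v-6\sum_c\iota_v(x,c)+O(\varepsilon_v\log p).\label{KS}
\end{align}
\end{lemma}
\begin{proof}
\textbf{Case 1:} $v\nmid p$ is finite. Both sides of \eqref{greenDisc} are the intersection multiplicity. Equation \eqref{KS} is the Kodaira--Spencer isomorphism $\omega^2\cong\Omega^1(\textrm{cusps})$ over $\Z[1/p]$.

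\textbf{Case 2:} $v\mid p$. The normalization of the $j$-line in $X$ over $\Z_p[\zeta_p]$ is semistable. Its special fiber is two Igusa curves crossing at the supersingular points. The cusps reduce to distinct smooth points, with $q^{1/w_c}$ as local parameter. See \cite[V.2]{DR73} and \cite[\S13.11]{KM85}.

The measure $\mu_v$ is supported on the two vertices. Each edge covers an edge for $X_0(p)$, so has length at most $3\log p$. The difference $\gr_v-\iota_v$ is the Green function of this graph, and it is bounded by a constant times the diameter. This gives \eqref{greenDisc}.

The expansions at the cusps show that $\eta$ has norm $1$ at one vertex and $|p|_v^6$ at the other. It has no zeros or poles on the annuli, so its logarithmic norm is linear along the edges. Its divisor is $\sum(w_c-6)c$. This gives \eqref{KS}.

\textbf{Case 3:} $v$ is archimedean. Put $f:=\gr_v(x,\cdot)-\iota_v(x,\cdot)$. This is continuous, and its Laplacian is a fixed multiple of $\mu'-\mu_v$, where $\mu'$ is harmonic measure on $\partial U_{v,x}$ seen from $x$. Both measures are supported in $\{\mathrm{ht}\leq4\}$ and give mass $O(r)$ to hyperbolic discs of radius $r$. The Dirichlet integral $\mathcal D$ of $f$ satisfies $\mathcal D\ll\osc f$, by integration by parts.

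On a disc of radius $r_0$ centered in $\{\mathrm{ht}\leq5\}$, the function $f$ is a harmonic function plus a potential of bounded size and energy. So its oscillation on the concentric disc of half the radius is $O(1+\sqrt{\mathcal D'})$, where $\mathcal D'$ is the Dirichlet integral over the disc.

The Schreier graphs of $\Gamma_1(p)\backslash\SL_2(\Z)$ are expanders by Selberg's theorem \cite[\S4.4]{Lub94}. Hence any two points of $\{\mathrm{ht}\leq5\}$ are joined by a chain of $O(\log p)$ such half discs, and the full discs may be taken to have bounded overlap. Outside this region $f$ is harmonic. Cauchy--Schwarz and the maximum principle give
\[
\osc f\ll\log p+\sqrt{\mathcal D\log p},
\]
whence $\osc f\ll\log p$. Since $\int f\,d\mu_v=O(1)$, this proves \eqref{greenDisc}.

On a small disc every term of \eqref{KS} is bounded. On the disc about a cusp $c$, use the coordinate $u=e^{2\pi i(\tau-2i)/w_c}$. Then $\iota_v(x,c)=-\log|u(x)|$, and at $x$ we have
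\[
|\Delta|\asymp|j|^{-1},\qquad \left|\frac{dq/q}{dz_{v,x}}\right|=\frac{w_c(1-|u|^2)}{|u|},\qquad 1\ll w_c(1-|u|^2)\leq p.
\]
This proves \eqref{KS}.
\end{proof}

\subsection{The global pairing}
For $x\neq y$ put $\lambda(x,y):=\sum_v\gr_v(x,y)$ and $\iota(x,y):=\sum_v\iota_v(x,y)\geq0$. If $t$ is an algebraic local parameter at $x$, put
\[
\lambda(x,x):=\sum_v\lim_{y\to x}\bigl(\gr_v(x,y)+\log|t(y)|_v\bigr),\qquad
\kappa(x):=-\sum_v\log\bigl|dt/dz_{v,x}\bigr|_v(x).
\]
Neither depends on $t$. Extend $\lambda$ bilinearly. On divisors of degree zero, $-\lambda$ is the N\'eron--Tate pairing, by N\'eron's local decomposition (see \cite{Zha93}).

Let $\xi:=N^{-1}j^*(\infty)$, and write $\langle x,y\rangle$ for the N\'eron--Tate pairing of $x-\xi$ and $y-\xi$.

\begin{lemma}\label{global}
For $x,y\in Y(\overline\Q)$ the following hold.
\begin{enumerate}[1.]
\item $\langle x,y\rangle=(h(x)+h(y))/N-\lambda(x,y)$.
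\item $\lambda(x,y)=\iota(x,y)+O(\log p)$ if $x\neq y$, and $\lambda(x,x)=-\kappa(x)+O(\log p)$.
\item $\bigl(\frac16-\frac2p\bigr)h(x)-O(p\log p)\leq\kappa(x)\leq\frac16h(x)+O(\log p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $N\gr_v(\cdot,\xi)$ and $\log^+|j|_v$ have the same Laplacian and both have mean zero. So $\lambda(x,\xi)=h(x)/N$. The divisor of $j$ pairs to zero with every point, by the product formula. Hence $\lambda(\xi,\xi)=N^{-1}\lambda(j^*(0),\xi)=0$. This proves part 1.

Part 2 follows from \eqref{greenDisc}.

Summing \eqref{KS} gives $\kappa(x)=\frac16h(x)-\sum_c\iota(x,c)+O(\log p)$, and hence the upper bound in part 3. By the Manin--Drinfeld theorem $\langle x,c\rangle=0$, that is,
\[
\lambda(x,c)=h(x)/N+\lambda(c,\xi).
\]
A point with $j=0$ has height zero and $\iota(\cdot,c)=0$. Taking $x$ to be such a point shows that $\lambda(c,\xi)=O(\log p)$. Therefore $\iota(x,c)=h(x)/N+O(\log p)$ for every $x$. Summing over the $p-1$ cusps gives the lower bound.
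\end{proof}

\section{Curves on the Square of the Modular Curve}
\subsection{Hecke curves}
For a divisor $A$ on $X\times X$, let $e_1(A)$ and $e_2(A)$ be its degrees over the two factors, and let $e(A)$ be their sum. Write $\Phi$ for the sum of a horizontal and a vertical fiber, so that $A\cdot\Phi=e(A)$. The form
\[
(A,A'):=e_1(A)e_2(A')+e_2(A)e_1(A')-A\cdot A'
\]
is the Rosati trace form of the endomorphisms of $J_1(p)$ induced by $A$ and $A'$. It is positive semidefinite, and we write $\|A\|^2:=(A,A)$. Adjunction and the Hurwitz formula show that every irreducible curve $C$ satisfies
\begin{equation}\label{adj}
-C^2\leq2g\,e(C).
\end{equation}

For $p\nmid n$ and $b\in G$, let $C_{n,b}$ be the closure of the set of pairs $((E,P),(E/W,bP))$ with $W$ cyclic of order $n$. These curves are irreducible and distinct, and each is invariant under the diagonal action of $G$. We have
\[
T_n=\sum_{a^2\mid n}C_{n/a^2,a},\qquad e(T_n)=2\sigma(n).
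\]
More generally, call a curve \textit{modular} if it is the closure of the image of the graph of an element of $\GL_2^+(\Q)$. Two distinct branches of modular curves in $Y\times Y$ meet transversally, and only at pairs of CM points.

Put
\[
\TT:=\sum_{n\leq B,\ p\nmid n}\frac{T_n}{n}.
\]
The goal of this section is the following estimate.

\begin{proposition}\label{nef}
If $0\leq A\leq\TT$, then every irreducible curve $C\subset X\times X$ satisfies
\[
A\cdot C\leq O\bigl(e(C)\,p\log^9p\bigr).
\]
\end{proposition}

For such an $A$ we have $e(A)\ll B$. By \eqref{adj} we also have
\[
\|A\|^2\ll B^2+g\sum_{n\leq B}\sigma(n)/n^2\ll B^2.
\]
So Cauchy--Schwarz gives, for any effective divisor $C$,
\begin{equation}\label{CS}
A\cdot C\leq O\bigl(B(e(C)+\|C\|)\bigr).
\end{equation}
This proves the proposition unless $\|C\|$ is large. We treat that case in the next two subsections.

\subsection{Very negative curves are modular}
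\begin{lemma}\label{modular}
Let $C$ be an irreducible curve with $\|C\|>3e(C)\log^8p$. Then $C^2<0$, $e(C)\leq p^2$, and $C$ is modular.
\end{lemma}
\begin{proof}
Write $e=e(C)$. The first two claims follow from $\|C\|^2\leq e^2-C^2$ and \eqref{adj}. Also $C$ is not a fiber.

Remove from the normalization of $C$ the points over cusps and the points where a projection ramifies. Each projection maps the fundamental group of what remains onto a subgroup of $\SL_2(\Z)$ of index at most $p^4$. By the Chinese remainder theorem, such a subgroup fails to surject onto $\SL_2(\F_\ell)$ for at most $4\log_2p$ primes $\ell$. So there is a prime $5\leq\ell\leq\log^2p$ for which both subgroups surject. By Serre's lifting lemma both are then dense in $\SL_2(\Z_\ell)$.

For $k=1,2$ let $S_k:=C_{\ell^{2k},\ell^{-k}}$. These correspondences are symmetric, and
\[
S_1=T_\ell^2\langle\ell\rangle^{-1}-(\ell+1),\qquad S_1^2=S_2+(\ell-1)S_1+\ell(\ell+1).
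\]
We claim that they commute with every geometric endomorphism of $J_1(p)$. There are no CM newforms of weight two and level $p$, since these would come from an everywhere unramified Hecke character of odd infinity type. So the Galois representation of each newform is absolutely irreducible on every open subgroup \cite[\S4]{Rib77}. An endomorphism can therefore link two newforms only if they have the same projective representation. The eigenvalue of $S_1$ depends only on the projective representation, and the claim follows.

Since $S_1$ has operator norm at most $\ell(\ell+1)$, the quadratic relation shows that $\|S\circ C\|\geq\|C\|/2$ for $S=S_1$ or $S=S_2$. The divisors $S\circ C$ and $C\circ S$ induce the same endomorphism, and $S$ has degree at most $2\ell^4$. Hence
\[
(S\circ C)\cdot(C\circ S)\leq2\ell^8e^2-\tfrac14\|C\|^2<0.
\]
By the choice of $\ell$, each of these two divisors has irreducible support. So the supports are equal.

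Let $\rho$ be the ratio of the pullbacks to $C$ of the hyperbolic area form under the two projections. It is real analytic outside a finite set. Take $(x,y)\in C(\C)$ outside a countable set, and take $y'\in S(y)$. By the equality of supports there is $x'\in S(x)$ with $(x',y')\in C$. Moreover, the germ of $C$ at $(x',y')$ is the image of its germ at $(x,y)$ under a pair of local isometries. So $\rho(x',y')=\rho(x,y)$.

Iterating, we find that a level set of $\rho$ projects onto a set containing all $S$-iterates of $y$. These are dense in $X(\C)$ \cite{COU01}. The closure of the level set therefore has positive measure, so $\rho$ is constant. Both metrics have curvature $-1$, so $\rho=1$. Thus a branch of $C$ lifts to the graph of an element of $\mathrm{PSL}_2(\R)$. As $C$ is algebraic, this element commensurates $\Gamma_1(p)$, and so it comes from $\GL_2^+(\Q)$.
\end{proof}

\subsection{Intersections of modular curves}
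\begin{proof}[Proof of Proposition \ref{nef}]
By \eqref{CS} we may assume that $C$ is as in Lemma \ref{modular}. Write $e=e(C)$. At a general point $((E,P),(E',P'))$ of $C$ there is a cyclic isogeny $\psi\colon E\to E'$, unique up to sign. Let $m$ be its degree. There are three cases.
\begin{enumerate}[(I)]
\item $\psi P=bP'$ or $\hat\psi P'=bP$ for some $b\in\F_p^\times$.
\item $p$ exactly divides $m$, and $\psi P=0=\hat\psi P'$.
\item Neither of these holds.
\end{enumerate}
Counting the orbit of $\ker\psi$ or $\ker\hat\psi$ under $\Gamma_1(p)$ gives $e\geq m$ in case (I) and $e\geq m/p$ in case (II).

In case (III) we have $e\geq p$. Indeed, the point of $C$ then determines either a line in $E[p]$ other than $\langle P\rangle$, or a cyclic group of order $p^2$ containing $P$. Each of these has an orbit of size $p$.

In cases (II) and (III), the Weil pairing attaches to the point a primitive $p$-th root of unity, constant on $C$ up to inversion. If $\psi P\neq0$, it is the pairing of $\psi P$ with $P'$. Otherwise write $P=(m/p)\tilde P$ with $\tilde P\in\ker\psi$, and pair $\tilde P$ with $P'$ under the duality between $\ker\psi$ and $\ker\hat\psi$. In both cases it is bilinear in $P$ and $P'$.

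\textbf{Case (III).} By bilinearity, the orbit of $C$ under the diagonal action of $G$ has size $o\geq(p-1)/4$. Let $\overline C$ be the sum of the orbit. By \eqref{adj},
\[
\|\overline C\|^2\leq o^2e^2+2oge\ll o^2e^2 .
\]
Since $A$ is invariant, \eqref{CS} gives $A\cdot C=A\cdot\overline C/o\leq O(Be)$.

In cases (I) and (II) we count intersections. As $C^2<0$, it suffices to bound the intersection of $C$ with the components of $\TT$ other than $C$.

\textbf{Intersections in $Y\times Y$.} The contribution of $T_n$ is at most the number of isomorphism classes of tuples $(E,E',\phi,\psi,P)$ of the following kind. Here $\phi\colon E\to E'$ has degree $n$ and is not proportional to $\psi$, and $\psi$, $P$ and $P'=\phi P$ satisfy the conditions attached to $C$.

Let $t$ be the trace of $\hat\psi\phi$, so $t^2<4nm$. By Hurwitz's formula \cite[\S2]{GK93}, the number of quadruples $(E,E',\phi,\psi)$ with given $n,t,m$ is
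\begin{equation}\label{hurwitz}
\ll\sum_{a\mid(n,t,m)}a\,H\Bigl(\frac{4nm-t^2}{a^2}\Bigr)\ll\sum_{a\mid(n,t,m)}\sqrt{nm}\,\log^2p,
\end{equation}
where $H(\cdot)$ is the Hurwitz class number.

Consider case (I). If $p\nmid m$ the two alternatives are equivalent, after changing $b$. So one of the following holds:
\begin{itemize}
\item $(\psi-b\phi)P=0$, and then $m-bt+b^2n\equiv0\pmod p$;
\item $p\mid m$ and $(\hat\psi\phi-b)P=0$, and then $t\equiv b\pmod p$.
\end{itemize}
There are at most $p$ choices for $P$, unless $\psi-b\phi$ is divisible by $p$. In that event there are at most $p^2$ choices, but Hurwitz's formula for $\phi$ and $(\psi-b\phi)/p$ saves a factor $p$ in \eqref{hurwitz}. So the number of tuples is $O(p)$ times the right side of \eqref{hurwitz}.

Fix $a\mid m$ and a range $K\leq n<2K$ with $K\leq B$. If $m<p$, then $t$ determines $n$ modulo $p$. If $m\geq p$, then $n$ determines $t$ modulo $p$. Either way there are $O(a^{-1}\sqrt{Km}\log p)$ possible pairs $(n,t)$ divisible by $a$. Weight by $1/n$ and sum over $a\leq B$ and dyadic $K$. The total is $O(pm\log^5p)=O(pe\log^5p)$.

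In case (II), both $\hat\psi\phi$ and its dual kill $P$, so $p\mid t$. The point $P$ lies in one line, and the Weil pairing leaves $O(1)$ choices for it. The total is
\[
\ll\sum_{n\leq B}\frac1n\sum_{a\mid n}\Bigl(1+\frac{\sqrt{nm}}p\Bigr)\sqrt{nm}\log^2p\ll\Bigl(\sqrt{Bm}+\frac{Bm}{p}\Bigr)\log^3p\ll pe\log^4p .
\]

\textbf{Intersections at cusps.} Let $u,u'$ be the standard parameters at a pair of cusps. A branch of $C$ there has the form $(u,u')=(s^{\beta'},\zeta's^{\alpha'})$ with $\zeta'$ a root of unity. The sum of $\alpha'+\beta'$ over all these branches is $(p-1)e$.

The branches of $T_n$ are sorted by the factorizations $n=\alpha\beta$. Those for $(\alpha,\beta)$ consist of at most $\beta$ Puiseux roots $u'=\zeta u^{\alpha/\beta}$. The corresponding isogenies of Tate curves multiply $\mu_p$ by $\alpha$ and the \'etale quotient by $\beta$. So they can pass through the given pair of cusps only if a specified one of $\alpha,\beta$ lies in a specified class of $G$.

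These branches meet a different branch $(s^{\beta'},\zeta's^{\alpha'})$ with total multiplicity at most
\[
\min(\alpha\beta',\alpha'\beta)\leq\min(\alpha,\beta)(\alpha'+\beta').
\]
The sum of $\min(\alpha,\beta)/\alpha\beta$ over the allowed pairs with $\alpha\beta\leq B$ is $O(\log^2p)$. So the cusps contribute $O(pe\log^2p)$.
\end{proof}

\section{Part One of the Proof: Closeness to Hecke Curves}
Let $A=\sum\gamma_CC$ be an effective $\Q$-divisor supported on curves $C_{n,b}$ with $n\leq B$. For a finite set $\Sigma\subset(Y\times Y)(\overline\Q)$, we measure the closeness of $\Sigma$ to $A$ by
\[
\lambda(A,\Sigma):=\sum_{(x,y)\in\Sigma}\ \sum_C\gamma_C\sum_{y'\in C(x)}\lambda(y',y).
\]
Points of $\Sigma$ are allowed to lie on $A$.

\begin{proposition}\label{slope}
Let $S\subset Y(\overline\Q)$ be a finite set of non-CM points, all of the same height $h\geq\log p$. Let $\Sigma\subseteq S\times S$, and let $\nu\geq1$ be an integer. Suppose that $\frac N2\Phi-A$ is nef and that $\nu\cdot\#S<N/2$. Then
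\[
\lambda(A,\Sigma)\leq O\Bigl(\#\Sigma\,\bigl(\nu h+e(A)\log p\bigr)+\frac{p^2\log p}{\nu^2}\sum_C(\gamma_C+\gamma_C^3)\,e(C)\Bigr).
\]
\end{proposition}

\subsection{The determinant}
Let $\MM:=M\boxtimes M$, which is numerically $N\Phi$. Let $k$ tend to infinity through integers for which $kA$ is integral, with all other data fixed. Put $V:=H^0(X\times X,\MM^k)$, with its supremum norms $\|\cdot\|_v$.

The module $\bigoplus_kH^0(X,M^k)$ is finitely generated over the homogeneous coordinate ring of the $j$-line, whose two generators have norm at most $1$ everywhere. So $V$ has a basis $(s_i)$ with $\|s_i\|_v\leq b_v$. Here the $b_v$ do not depend on $k$, and almost all equal $1$.

Suppose that $l_1,\ldots,l_{\dim V}$ is a basis of the dual of $V\otimes\overline\Q$. Put $V_i:=\bigcap_{i'<i}\ker l_{i'}$. Say that $l_i$ has \textit{cost} at most $\sum_v\log a_{i,v}$ if
\[
|l_i(s)|_v\leq a_{i,v}\|s\|_v\qquad\textrm{for all }v\textrm{ and all }s\in V_i\otimes\C_v .
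\]
At each place, a unitary or unimodular change of the basis $(s_i)$ makes the matrix $(l_i(s_{i'}))$ triangular. The product formula for its determinant then gives
\begin{equation}\label{productFormula}
\sum_i\mathrm{cost}(l_i)\geq-o(k^3).
\end{equation}

We will use Taylor coefficients as functionals. Expand $s$ at $(x,y)$, using algebraic local parameters and an algebraic frame. Order the monomials $z^aw^b$ by total degree, and then by $a$. Suppose that all earlier coefficients vanish on $V_i$. Then Cauchy's estimate on $U_{v,x}\times U_{v,y}$ shows that the coefficient of $z^aw^b$ has cost at most
\begin{equation}\label{cauchy}
k\bigl(h(x)+h(y)\bigr)+a\kappa(x)+b\kappa(y)+O(k).
\end{equation}
For $a=0$ it is enough that the coefficients of $1,w,\ldots,w^{b-1}$ vanish.

\subsection{The proof}
We choose the functionals in three steps.

\textbf{Step 1: vanishing along $A$.} Take the components $C$ of $A$ in turn, and for each take $m=0,\ldots,k\gamma_C-1$. At this stage the current subspace vanishes to order at least $m$ along $C$.

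As long as it does not vanish to order $m+1$, the coefficient of $w^m$ is a nonzero functional on it at all but finitely many points $(x,y)\in C$. Choose such a point with $j(x)$ a root of unity. Then $h(x)=0$, and $h(y)\ll\log p$ by the bound for the change of height under an isogeny \cite{Paz19}. By \eqref{cauchy} and Lemma \ref{global}, the cost is at most $O((k+m)\log p)$.

By \eqref{adj}, the number of functionals needed for this $C$ and $m$ is at most
\[
h^0\bigl(C,\MM^k(-mC)\bigr)\ll(k+m)p^2e(C).
\]
The step ends at the subspace $H^0(\MM^k(-kA))$. Its total cost is at most
\begin{equation}\label{costOne}
O\Bigl(k^3p^2\log p\sum_C(\gamma_C+\gamma_C^3)e(C)\Bigr).
\end{equation}

\textbf{Step 2: jets at $\Sigma$.} Blow up $\Sigma$, and let $\mathcal E$ be the exceptional divisor. The strict transforms of $S\times X$ and of $X\times S$ are effective and have no common component other than exceptional curves. It follows that $\#S\cdot\Phi-\mathcal E$ is nef. Since $\nu\cdot\#S<N/2$, the class $\frac N2\Phi-\nu\mathcal E$ is ample. Adding the nef class $\frac N2\Phi-A$ shows that $\MM-A-\nu\mathcal E$ is ample.

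By Serre vanishing, for large $k$ the jets of order less than $k\nu$ at the points of $\Sigma$ are independent on $H^0(\MM^k(-kA))$. We use all of them, one point at a time and in the order fixed above. There are $(\frac12+o(1))k^2\nu^2$ for each point.

Fix $(x,y)\in\Sigma$. As $x$ is not CM, at most one branch of $A$ passes through $(x,y)$, and it is a graph over the first factor. Let $m$ be its multiplicity in $kA$, with $m=0$ if there is none. The first monomial of a local equation of $kA$ is then $w^m$. So our functionals may be taken to be the coefficients of $z^aw^{b+m}$ in $s$, for $a+b<k\nu$. On the current subspace all earlier coefficients vanish.

We now improve on \eqref{cauchy}. At a place $v$, use the disc coordinates and the analytic frame from \S\ref{heights}. On the closed bidisc of radius $r<1$, write $s=fs'$, where $f$ is an equation for $kA$. Let $\mathfrak m_r$ denote the Mahler measure on $|z|=|w|=r$ if $v$ is archimedean, and the Gauss norm of radius $r$ otherwise. It is multiplicative and at most the supremum norm. It is also at least the size at radius $r$ of the first term of a power series. In the archimedean case this follows from subharmonicity, since the first monomial is the unique minimum of a positive linear weight.

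Subharmonicity in $z$ and Jensen's formula, or their non-archimedean analogues, give
\[
\mathfrak m_r(f)\geq\mathfrak m_r\bigl(f(0,\cdot)\bigr)=|f_m|_v\,r^m\prod_{w'}\frac r{|w'|_v}.
\]
Here $f_m$ is the coefficient of $w^m$, and $w'$ runs over the nonzero roots of $f(0,\cdot)$ in the disc, with multiplicity. The first term of $s$ is the product of the first terms of $f$ and $s'$. Letting $r\to1$, we find that Cauchy's bound for the first coefficient of $s$ improves by the factor
\[
\exp\Bigl(-k\sum_C\gamma_C\sum_{y'\in C(x),\ y'\neq y}\iota_v(y,y')\Bigr).
\]

Sum over $v$ and apply part 2 of Lemma \ref{global}. The term $m\kappa(y)$ in \eqref{cauchy} accounts for the term $y'=y$ of $\lambda(A,\{(x,y)\})$. By part 3, $a\kappa(x)+b\kappa(y)\leq O(k\nu h)$. So each functional at $(x,y)$ has cost at most
\begin{equation}\label{costTwo}
-k\,\lambda\bigl(A,\{(x,y)\}\bigr)+O\bigl(k\nu h+k\,e(A)\log p\bigr).
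\end{equation}

\textbf{Step 3: the remaining sections.} The pairs $(x,y)$ for which $j(x)$ and $j(y)$ are roots of unity are Zariski dense. Complete the basis with evaluations at such pairs. No disc is needed to bound an evaluation, so each has cost at most $k(h(x)+h(y))=0$.

Now insert \eqref{costOne} and \eqref{costTwo} in \eqref{productFormula}, divide by $k^3\nu^2/2$, and let $k\to\infty$. This proves Proposition \ref{slope}. \qed

\section{Part Two of the Proof: Using Rank Zero}
\subsection{The height bound}
We prove Theorem \ref{heightThm}. Let $D$ be the set of the $d$ conjugates of $x$, and put $h:=h(x)$. Suppose that
\begin{equation}\label{large}
h\geq c_0\,pd\log^2p
\end{equation}
for a large absolute constant $c_0$. By Lemma \ref{global}, every $y\in D$ has $\lambda(y,y)\leq-h/7$.

Let $\delta\in J_1(p)(\Q)\otimes\C$ be the class of $\sum_{y\in D}(y-\xi)$. Extend the N\'eron--Tate pairing to a Hermitian form on this space. Since $\iota\geq0$, Lemma \ref{global} gives
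\begin{equation}\label{normD}
\langle\delta,\delta\rangle\leq\frac{2d^2h}N+\frac{dh}6+O(d^2\log p)\leq\frac{dh}5 .
\end{equation}

Let $f=\sum a_nq^n$ be a newform in $S_2(\Gamma_1(p))$. The functional equation gives
\[
L(f,1)=\sum_{n\geq1}\frac{a_n}ne^{-2\pi n/p}+\epsilon_f\sum_{n\geq1}\frac{\overline{a_n}}ne^{-2\pi n},\qquad|\epsilon_f|=1 .
\]
As $|a_n|\leq2n$, the second sum is less than $0.004$ in absolute value. As $|a_p|\leq\sqrt p$, the terms of the first sum with $p\mid n$ or $n>B$ contribute $O(p^{-1/2})$. Choose rational numbers $0\leq c_n\leq1/n$ very close to $e^{-2\pi n/p}/n$, and put
\[
\LL:=\sum_{n\leq B,\ p\nmid n}c_nT_n\leq\TT .
\]
Then $c_1\geq0.99$. Whenever $L(f,1)=0$, the eigenvalue of $\LL$ on $f$ has absolute value at most $0.01$.

Kato \cite[Corollary 14.3]{Kat04} proves that if $L(f,1)\neq0$, then the quotient $A_f$ of $J_1(p)$ has finitely many rational points. So only newforms with $L(f,1)=0$ occur in $J_1(p)(\Q)\otimes\C$. The $T_n$ are commuting normal operators for the N\'eron--Tate form. With \eqref{normD} this gives $\langle\LL\delta,\delta\rangle\leq dh/500$.

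By Manin--Drinfeld, $T_n\xi-\sigma(n)\xi$ is torsion. Since heights are nonnegative, part 1 of Lemma \ref{global} gives $\langle\LL\delta,\delta\rangle\geq-\lambda(\LL,D\times D)$. Therefore
\begin{equation}\label{kato}
\lambda(\LL,D\times D)\geq-\frac{dh}{500}.
\end{equation}
The terms $c_1\lambda(y,y)$ contribute at most $-0.99\,dh/7$ to the left side. We will show that the other terms cannot make up the difference.

Let $H\subseteq G$ be the stabilizer of $D$. It acts freely on $D$, so $\#H\leq d$. The translates of $D$ by distinct cosets of $H$ are disjoint. Fix a small absolute constant $\epsilon>0$, and put
\[
t:=\lfloor p/\log^{10}p\rfloor,\qquad\nu:=\lfloor\epsilon t/d\rfloor\geq1,\qquad S:=G\cdot D .
\]
Then $\nu\cdot\#S\leq\epsilon tp<N/2$.

Let $A'=\sum_{b\in H}(1\times b)A_b$, where the $A_b$ are $\Q$-divisors with $0\leq A_b\leq\TT$. Let $\Sigma'\subseteq D\times D$ be stable under the diagonal action of $H$. We apply Proposition \ref{slope} to
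\[
A:=\frac t{\#H}A',\qquad\Sigma:=G\cdot\Sigma' .
\]
By Proposition \ref{nef}, $A\cdot C\leq O(e(C)p^2/\log p)$ for every irreducible $C$. So $\frac N2\Phi-A$ is nef.

For fixed $n$, the coefficients of the curves $C_{n,b}$ in $A'$ are $O(1/n)$, and their sum is $O(\#H/n)$. Hence the coefficients of $A$ satisfy $\sum\gamma_C^3e(C)\ll t^3/(\#H)^2$. The set $\Sigma$ consists of $\#G/\#H$ disjoint translates of $\Sigma'$, all equally close to $A$. Dividing the conclusion of Proposition \ref{slope} by $t\,\#G/(\#H)^2$, we get
\begin{equation}\label{applied}
\lambda(A',\Sigma')\leq O\Bigl(\#\Sigma'\Bigl(\frac{\epsilon h\,\#H}d+e(A')\log p\Bigr)+\frac{pd^2\log p}{\epsilon^2}\Bigl(1+\frac{\#H\,e(A')}{t^2}\Bigr)\Bigr).
\end{equation}

Put $R:=\epsilon dh+\epsilon^{-2}pd^2\log^2p$, and note that $dB/t^2\ll\log p$. We use \eqref{applied} three times.
\begin{enumerate}[1.]
\item Take every $A_b$ equal to $\LL-c_1T_1$, and take $\Sigma'=D\times D$. Then $e(A')\ll\#H\cdot B$, and the left side is $\#H\cdot\lambda(\LL-c_1T_1,D\times D)$. So
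\[
\lambda(\LL-c_1T_1,D\times D)\leq O(R).
\]
\item Take every $A_b$ equal to $T_1$, and let $\Sigma'$ be the set of $(y,y')\in D\times D$ with $y'\notin Hy$. In the same way, the sum of $\lambda(y,y')$ over these pairs is at most $O(R)$.
\item Take $A_1=0$ and $A_b=T_1$ for $b\neq1$, and let $\Sigma'$ be the diagonal of $D\times D$. Now $\#\Sigma'=d$ and $e(A')\leq2d$. So
\[
\sum_{y\in D}\ \sum_{b\in H,\ b\neq1}\lambda(by,y)\leq O(R).
\]
\end{enumerate}
These three sums cover every term of $\lambda(\LL,D\times D)$ except those of $c_1\sum_{y\in D}\lambda(y,y)$. With \eqref{kato} we obtain
\[
-\frac{dh}{500}\leq-\frac{0.99\,dh}7+O\bigl(\epsilon dh+\epsilon^{-2}pd^2\log^2p\bigr).
\]
Choose $\epsilon$ small and then $c_0$ large. This contradicts \eqref{large}, and Theorem \ref{heightThm} follows. \qed

\subsection{Primes of degree one}
We prove Theorem \ref{primesThm}. Let $E_{/F}$ have an $F$-rational point of order $p$. At most $O(Z^{3/2}/p)$ integers $\ell\leq Z$ lie within $2\sqrt Z+1$ of a multiple of $p$. Let $\ell$ be any other prime counted by $\pi_F(Z)$, and let $\mathfrak l\mid\ell$ be a prime of $F$ with residue field $\F_\ell$.

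Whatever the reduction type at $\mathfrak l$, the identity component of the special fiber of the N\'eron model has between $\ell+1-2\sqrt\ell$ and $\ell+1+2\sqrt\ell$ rational points. By the choice of $\ell$, this number is prime to $p$. Torsion of order prime to $\ell$ injects into the special fiber, so $p$ divides the order of the component group. Hence the reduction is multiplicative, and $\mathrm{ord}_{\mathfrak l}\,j(E)\leq-p$.

If there are $s\geq1$ such primes $\ell$, then $E$ is not CM, and $d\,h(j(E))\geq sp\log2$. The corresponding point of $Y$ has degree at most $d$. So Theorem \ref{heightThm} gives $s\ll d^2\log^2p$. This proves Theorem \ref{primesThm}. \qed

\subsection{Radical extensions}\label{radical}
We prove Theorem \ref{mainThm}. Constants may now depend on $F_0$. Suppose that $p>c(F_0)\,d\log^{20}2d$ with $c(F_0)$ large. Then $p$ is large and $d\leq p/\log^{20}p$. Put $Z:=p^2/\log^6p$. Theorem \ref{primesThm} gives
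\begin{equation}\label{few}
\pi_F(Z)\ll p^2/\log^9p .
\end{equation}

Refine the chain defining $F$ so that each step adjoins a real root of $X^r-a$, with $r$ an odd prime, and delete the trivial steps. Each of these polynomials is then irreducible, so each $r$ divides $d$.

Suppose that no such $r$ divides $\ell(\ell-1)$. Then a prime with residue field $\F_\ell$ at one stage has a prime with residue field $\F_\ell$ above it at the next. Indeed, if $r$ does not divide the valuation of $a$, the prime is totally ramified. Otherwise $a$ is an $r$-th power in the completion, by Hensel's lemma.

It remains to count such $\ell$ having a factor of degree one in $F_0$. Let $L$ be the Galois closure of $F_0$ with $\zeta_r$ adjoined for every odd prime $r$ ramified in $F_0$. Consider the primes $\ell\leq Z$ whose Frobenius class in $L$ is that of complex conjugation. They have a factor of degree one in $F_0$, and they are congruent to $-1$ modulo each of these $r$.

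The Bombieri--Vinogradov theorem holds for this set of primes with some positive level of distribution, for moduli prime to the discriminant of $L$ \cite{MM87}. By the fundamental lemma of the sieve there is a $\theta>0$ such that, for $\gg Z/\log^2Z$ of these primes, $\ell-1$ has no odd prime factor below $Z^\theta$.

The integer $d$ has $O(1)$ prime factors $r\geq Z^\theta$, and each divides $\ell-1$ for at most $Z^{1-\theta}$ values of $\ell$. Discard these values and the primes dividing $d$. We are left with
\[
\pi_F(Z)\gg Z/\log^2Z\gg p^2/\log^8p .
\]
For large $p$ this contradicts \eqref{few}, which completes the proof of Theorem \ref{mainThm}. \qed

\end{document}
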